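\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{open}{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The small eigenvalues of random triangulated surfaces in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We endow a uniform triangulation of genus proportional to its size with the hyperbolic metric of its conformal class. We prove that its Laplace eigenvalues converge to constants, that its spectral gap stays positive, and that only boundedly many eigenvalues lie below $1/4-\eps$. The gap tends to the optimal value $1/4$ whenever the number of vertices is sublinear. The proof resamples the unicellular map dual to a spanning tree, and needs no precise enumeration.
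\end{abstract}

\section{Introduction}

Angel, Chapuy, Curien and Ray \cite{ACCR} found the local limit of unicellular maps of linear genus, and Budzinski and Louf \cite{BL} later did the same for triangulations. These limits are called hyperbolic by analogy. But a triangulation of genus at least $2$ is also a hyperbolic surface in the literal sense, through the uniformization theorem. Our purpose is to describe this surface at large scale.

\medskip

Much is now known about the \emph{graph} of a high genus triangulation. Its local limit is the planar stochastic hyperbolic triangulation (PSHT) of Curien \cite{Cur,BL}. It has logarithmic diameter \cite{BCL}, and Lions \cite{Lions} has determined its typical distances. It is not an expander, because it contains regions of logarithmic size with a very short boundary \cite{BCL}.

For random \emph{hyperbolic surfaces} the central question has been the spectral gap, which in large genus is at most $1/4+o(1)$. After the work of Hide and Magee \cite{HM}, this value was shown to be typical for the Weil--Petersson measure \cite{AM} and for random covers \cite{MPvH}, as in Friedman's theorem for graphs \cite{Fri}. Closest to us is the model of Brooks and Makover \cite{BM}, in which $2n$ triangles are glued with no constraint on the genus. They proved that the gap stays positive, and Shen and Wu \cite{SW} proved that it tends to $1/4$. That model has only about $\log n$ vertices, and its hyperbolic metric is a small perturbation of an explicit one made of ideal triangles \cite{Bro}. When there are linearly many vertices, the metric depends on the triangulation in a non-local and non-explicit way. To our knowledge, even a positive gap was not known in this case.

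A \textbf{triangulation} is a rooted map on a closed orientable surface whose faces have degree $3$, loops and multiple edges being allowed. With $2n$ faces and genus $g$ it has $v=n+2-2g$ vertices. Given $g_n\le(n+1)/2$, let $T_n$ be a uniform triangulation with $2n$ faces and genus $g_n$. Making its faces equilateral gives a compact Riemann surface $X_n$, its \textbf{Belyi surface}. We give $X_n$ its metric of curvature $-1$, and write
\[
0=\lambda_0(X_n)<\lambda_1(X_n)\le\lambda_2(X_n)\le\cdots
\]
for the eigenvalues of the Laplacian.

\begin{thm}\label{thm:main}
Assume that $g_n/n\to\theta\in(0,1/2]$. There are numbers $0<\Lambda_1(\theta)\le\Lambda_2(\theta)\le\dots\le1/4$, which are continuous functions of $\theta$, such that for every $k\ge1$
\[
\lambda_k(X_n)\xrightarrow[n\to\infty]{(\P)}\Lambda_k(\theta).
\]
Moreover
\[
\lim_{k\to\infty}\Lambda_k(\theta)=\frac14\quad\text{for every }\theta,
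\qquad\text{and}\qquad\Lambda_1(1/2)=\frac14 .
\]
\end{thm}

Thus $X_n$ has a spectral gap although its graph has none, and the number of its eigenvalues below $1/4-\eps$ is bounded in terms of $\theta$ and $\eps$. Local convergence alone would bound this number only by $o(n)$. The case $\theta=1/2$ contains the theorem of \cite{SW}, without its rate, and extends it to any prescribed number $v=o(n)$ of vertices. By continuity, the gap exceeds $1/4-\eps$ as soon as $v/n$ is small enough. We do not prove that $\Lambda_1(\theta)=1/4$ for $\theta<1/2$, but we reduce this to a question on the PSHT alone.

A bounded number of exceptional eigenvalues has no effect on distances, which turn out not to depend on $\theta$.

\begin{thm}\label{thm:dist}
Under the same assumption, let $x_n,y_n$ be independent points of $X_n$, uniform for the hyperbolic area. The injectivity radius at $x_n$ tends to infinity in probability, the inverse of the systole of $X_n$ is tight, and
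\[
\frac{d_{X_n}(x_n,y_n)}{\log g_n}\xrightarrow[n\to\infty]{(\P)}1 .
\]
\end{thm}

Section~\ref{sec:unif} recalls the enumeration we need and shows that the hyperbolic metric converges locally. An eigenfunction with a small eigenvalue could then escape the local limit in two ways. It could be spread over the surface while being uncorrelated with the local structure; we exclude this in Section~\ref{sec:hidden}, by a surgery on unicellular maps. It could also concentrate on a small set; we exclude this in Section~\ref{sec:small}. The theorems are proved in Section~\ref{sec:limit}.

\section{Enumeration and uniformization}\label{sec:unif}

We write $g=g_n$, and ``whp'' for ``with probability tending to $1$''. Constants may depend on $\theta$. Let $\tau(n,g)$ be the number of triangulations with $2n$ faces and genus $g$, and let $\kappa_c=1/(12\sqrt3)$.

\begin{thm}[\cite{BL,GJ}]\label{thm:BL}
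Let $g_n/n\to\theta$.
\begin{enumerate}
\item If $\theta\in(0,1/2)$, then $T_n$ converges locally to a PSHT, which is a one-ended planar triangulation with finite degrees. Moreover $\tau(n-1,g_n)/\tau(n,g_n)\to\kappa_\theta$, where $\kappa_\theta\in(0,\kappa_c)$ is continuous in $\theta$.
\item If $\theta\in[0,1/2]$, then $\tau(n,g_n)=n^{2g_n}e^{f(\theta)n+o(n)}$, where $f$ is continuous and $f(0)=\log(1/\kappa_c)$.
\item For $n\ge3$ and $g\geq 1$ we have $\tau(n,g)\ge n^2\tau(n-2,g-1)$.
\end{enumerate}
\end{thm}

By the second item and compactness, for every $\kappa<\kappa_c$ there is $C$ such that
\begin{equation}\label{eq:crude}
\tau(m,g')\le C^{1+g'}\kappa^{-m}m^{2g'}\qquad\text{for all }m\ge1,\ g'\ge0.
\end{equation}

\paragraph{The local limit.}
Let $\Theta$ be the cubic graph dual to $T_n$. We call its vertices \emph{nodes} and its half-edges \emph{darts}. Number the darts from $1$ to $6n$ and fix a permutation $\sigma$ whose cycles are the nodes. Let $\cA_n$ be the set of fixed-point-free involutions $\alpha$ such that $\langle\sigma,\alpha\rangle$ is transitive and $\sigma\alpha$ has $v$ cycles. Then $|\cA_n|=\tau(n,g)(2n)!\,3^{2n}/6n$, and $T_n$ is a uniform element of $\cA_n$ rooted at a uniform dart. From now on, local convergence refers to balls of $\Theta$.

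For $\theta<1/2$ let $\omega$ be the limiting PSHT. For $\theta=1/2$ let $\omega$ be the Farey triangulation, whose dual is the trivalent tree. We have $T_n\to\omega$ in this case too. Indeed $|\cA_n|=(6n-1)!!\,n^{-o(n)}$, while by a first moment bound a uniform pairing has $\lceil\delta n\rceil$ disjoint cycles of bounded length with probability at most $C^n/\lceil\delta n\rceil!$.

The law of $\omega$ is invariant under moving the root by $\sigma$ or $\alpha$, and it is ergodic. Ergodicity is proved in \cite{Cur} for the loopless PSHT, and can be seen here as follows. An invariant event can be read far along a random walk, which is transient. It is therefore unaffected when a neighbourhood of the root is replaced by another of the same perimeter. Conditioning on it gives a weakly Markovian triangulation, hence a mixture of PSHTs by \cite[Theorem 2]{BL}. Distinct PSHTs are mutually singular, so the event is trivial.

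Since ergodic laws are extremal, the empirical distribution of the balls of $T_n$ converges in probability. We also use the following standard fact. If marks on $T_n$ converge jointly with $T_n$ to a measurable function of $\omega$, then a function of a bounded ball approximates them at all but an arbitrarily small proportion of the darts.

\paragraph{Two metrics.}
Let $Y_n$ be $X_n$ minus the vertices of $T_n$. Its complete hyperbolic metric is obtained by gluing ideal triangles without shear. It is tiled by one copy per dart of the usual fundamental domain $\FF$ of the modular group, which has area $\pi/3$. The graph $\Theta$ is drawn on $Y_n$ with geodesic edges of length $\log3$. Each face of $\Theta$ is conformally a disc centred at a vertex of $T_n$, and by symmetry its sides are arcs of equal length.

Let $\mu$ and $\mu_Y$ be the area measures of $X_n$ and $Y_n$, and let $\rho_n=d\mu/d\mu_Y$. The Schwarz lemma gives $\rho_n\le1$. Distances and areas refer to $X_n$ unless we say otherwise. The same constructions give surfaces $Y_\infty\subset X_\infty$ from $\omega$, with $X_\infty=Y_\infty=\HH^2$ if $\theta=1/2$.

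The next lemma rests on a Gauss--Bonnet formula in expectation, in the spirit of \cite{AHNR}.

\begin{lemma}\label{lem:unif}
Almost surely $X_\infty$ is conformally $\HH^2$. In a coupling where $T_n\to\omega$, the metric of $X_n$ converges in probability to that of $X_\infty$, uniformly on compact sets.
\end{lemma}

\begin{proof}
Glue the triangles within distance $R$ of the root, and let $\rho^{(R)}$ be the density of the Poincar\'e area of the interior of this surface. It is a function of a bounded ball and it dominates $\rho_n$. On $\omega$ it decreases to the Poincar\'e density $\rho$ of $X_\infty$, where $\rho=0$ if $X_\infty\cong\mathbb C$. On the root domain, the Gauss--Bonnet formula gives
\[
\E\int_\FF\rho_n\,d\mu_Y=\frac{4\pi(g-1)}{6n}\longrightarrow\frac{2\pi\theta}3 .
\]
Hence $\E\int_\FF\rho\,d\mu_Y\ge2\pi\theta/3$, and $X_\infty\cong\HH^2$ by ergodicity.

We claim that equality holds. This is clear for $\theta=1/2$. Otherwise let $u=-\frac12\log\rho\ge0$. On $Y_\infty$ we have $\operatorname{div}\nabla u=1-\rho\in[0,1]$, so $|\nabla u|\le C(1+u)$. Near a vertex, $u$ equals $-\log|z|-\log\log(1/|z|)$ plus a smooth function. Let $\chi$ decrease smoothly from $1$ to $0$ on $[M,M+1]$, and let $D$ be the face of $\Theta$ around the root vertex $o$. Green's formula gives
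\[
\int_D(1-\rho)\,d\mu_Y\ \ge\ \int_{\partial D}\chi(u)\,\partial_{\mathbf n}u+\int_D|\chi'(u)|\,|\nabla u|^2 d\mu_Y .
\]
The last integral has $\liminf$ at least $2\pi$ as $M\to\infty$. The flux through an edge of $\Theta$ is bounded and antisymmetric. So when we divide by $\deg o$ and take expectations, the boundary term vanishes by mass transport. By Fatou's lemma and Euler's formula,
\[
\E\int_\FF(1-\rho)\,d\mu_Y\ge2\pi\,\E\frac1{\deg o}=\frac{\pi(1-2\theta)}3,
\]
which proves the claim.

It follows that $\E\int_\FF(\rho^{(R)}-\rho_n)\,d\mu_Y\to0$ as $n$ and then $R$ tend to infinity. Thus $\rho_n\to\rho$ locally in $L^1$. On a disc, all these metrics are pull-backs of the Poincar\'e metric by holomorphic maps, so Montel's theorem makes the convergence locally uniform.
\end{proof}

\paragraph{The averaging operator.}
Fix a Lipschitz radial probability density on $\HH^2$ supported in the unit ball. Let $A$ be the corresponding averaging operator on any hyperbolic surface. Then $A=h(\Delta)$, where the Selberg transform $h$ decreases strictly on $[0,1/4]$ from $1$ to $h_0:=h(1/4)$, and $|h|\le h_0$ on $[1/4,\infty)$; see \cite{Iwa}. On $\HH^2$ the norm of $A$ is $h_0$. On $X_n$ we use the scalar product $\langle f,f'\rangle=\frac1n\int ff'\,d\mu$.

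Let $\cH$ be the Hilbert space of functions $\phi(\omega,z)$, $z\in\FF$, with $\|\phi\|^2=6\,\E\int_\FF\phi^2\rho\,d\mu_Y$. By moving the root, $\phi$ defines a function on all of $X_\infty$, and averaging this function defines an operator $\bA$ on $\cH$. It is a self-adjoint Markov operator by mass transport. By ergodicity its only fixed vectors are the constants.

A bounded $\phi$ depending on a bounded ball of $\omega$ defines a function $J_n\phi$ on $X_n$. For general $\phi\in\cH$ we define $J_n\phi$ by letting such approximations converge slowly with $n$. Lemma~\ref{lem:unif} and the convergence of the empirical distribution give
\begin{equation}\label{eq:J}
\E\big|\langle J_n\phi,J_n\psi\rangle-\langle\phi,\psi\rangle\big|\to0,\qquad
\E\|AJ_n\phi-J_n\bA\phi\|^2\to0 .
\end{equation}

\section{Hidden functions}\label{sec:hidden}

Let $f_n$ be a function on $X_n$ determined by $\alpha$. We call $(f_n)$ \textbf{uniformly integrable} if for every $\eta>0$ there is a uniformly bounded sequence $(f'_n)$ with $\limsup\E\|f_n-f'_n\|^2\le\eta$. We call it \textbf{hidden} if $\langle f_n,J_n\phi\rangle\to0$ in probability for every $\phi\in\cH$.

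\begin{thm}\label{thm:hidden}
If $(f_n)$ is uniformly integrable and hidden, then
\[
\limsup_{n\to\infty}\E\big[\langle f_n,Af_n\rangle-h_0\|f_n\|^2\big]\le0 .
\]
\end{thm}

We will resample a small proportion of the edges of a unicellular map. A function violating the theorem would nearly survive this operation, and would then lie close to a space of dimension $o(n)$. Such a space is too small to remember how the edges were paired. So the contributions of different branches to the function are uncorrelated, and a variance computation of Kesten--Stigum type \cite{KS} shows that their sum vanishes.

Constraining eigenvectors by entropy is an idea of Backhausz and Szegedy \cite{BSz}. Edge resampling is used for regular graphs in \cite{BHY}, and re-pairing according to neighbourhood types comes from \cite{BC}.

\subsection{From triangulations to unicellular maps}

We use the classical opening along a spanning tree; see \cite{BeCh}. Given a spanning tree of $T_n$, let $\beta$ be obtained from $\alpha$ by turning the darts dual to the tree into fixed points, called \emph{legs}. The nodes and the $2$-cycles of $\beta$ form a unicellular map $G_n$; that is, $\sigma\beta$ is a single cycle. Along this cycle $\alpha$ pairs the legs without crossings. Reading from dart $1$, we mark each leg with an opening or a closing parenthesis.

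Conversely, take any $\beta$ such that $\sigma\beta$ is a single cycle, with $v-1$ legs of each kind. Matching the parentheses cyclically gives an element of $\cA_n$, its \emph{closure}.

If $\theta=1/2$ there are $o(n)$ legs and any spanning tree will do. If $\theta<1/2$ we choose it as follows. Give the darts independent uniform labels $\xi\in[0,1]$. A measure preserving, locally finite Borel graph whose components are infinite and not two-ended has a measurable spanning forest with one-ended components \cite{CGMT}. So $\omega$ has such a forest, which is an equivariant function of $(\omega,\xi)$. Approximating it by local rules, we get subgraphs of $T_n$ converging locally to it. They have $o(n)$ components. They have $v+o(n)$ edges, since the forest has one outgoing edge per vertex. We turn them into spanning trees by changing $o(n)$ edges.

In both cases $G_n$ converges locally to a spanning tree of the dual of $\omega$. In the limit each edge of the forest cuts off a finite subtree, so each parenthesis finds its partner at finite distance. Hence every ball of $\omega$ is determined by a finite ball of this tree.

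\medskip

Next we discretize $A$. Choose disjoint compact cells $\FF_1,\dots,\FF_m\subset\FF$ of small diameter which cover all but a small area. A \emph{site} is a cell in the domain of some dart. Let $\Pi$ be the orthogonal projection on the span of the indicators of the sites. If $|f|\le M$, then $Af$ and $A\Pi f$ are $CM$-Lipschitz on $X_n$, hence on $Y_n$. Therefore
\[
\langle f,Af\rangle-\langle\Pi f,A\Pi f\rangle=\langle(1-\Pi)f,\,Af+A\Pi f\rangle
\]
is as small as we like, and the same holds in mean for uniformly integrable sequences.

In the basis of normalized indicators, $\Pi f_n$ is a function $F=F_n$ on sites and $h_0^{-1}\Pi A\Pi$ is a symmetric matrix with non-negative entries. By Lemma~\ref{lem:unif} this matrix converges locally to a function of $\omega$ of norm at most $1$, and its range at a uniform site is tight. Erase the entries between sites at distance more than $r$ in $G_n$. Round the others down to a fine grid whose positive points are not atoms of the limiting entries. Call the result $a$. Its limit still has norm at most $1$. By uniform integrability, the effect on the quadratic form at $F$ is small when $r$ is large and the grid is fine.

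We record in the mark of each dart the rows of $a$ at its sites, indexed by paths in $G_n$. Marks then range over a finite set, and in the limit they are functions of $(\omega,\xi)$. On any marked graph, the marks define a symmetric operator on the universal covering tree, and hence on the graph; if the two records of an entry disagree we take the smaller. All local formulas below are computed in the covering tree. For $G_n$ this matters at only $o(n)$ sites, which are negligible by uniform integrability.

It is now enough to prove that
\begin{equation}\label{eq:goal}
\limsup\E\big[\langle F,aF\rangle-\|F\|^2\big]\le0,\qquad\text{where }\|F\|^2=\frac1n\sum_xF(x)^2,
\end{equation}
for a uniformly integrable $F$ such that
\begin{equation}\label{eq:hid}
\langle F,\phi\rangle\xrightarrow{(\P)}0\quad\text{for each bounded function $\phi$ of a marked and labelled ball.}
\end{equation}
Our $F$ satisfies \eqref{eq:hid}. Indeed, the marks and the areas of the cells are approximately local functions of $(T_n,\xi)$. Since $f_n$ does not depend on $\xi$, averaging a local function over $\xi$ changes its scalar product with $F$ by a term of variance $O(1/n)$.

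\subsection{Surgery}

Fix $\eps>0$ and an integer $R$, and write $G=G_n$. The \emph{type} of a dart is its marked ball of radius $R$ in the covering tree, with the first $R$ digits of the labels. Select each edge of $G$ independently with probability $\eps$ and orient it at random. Let $S$ be the set of tails, so that $\beta S$ is the set of heads. Permute the heads uniformly among the selected edges whose tails have the same type, and call the resulting marked graph $G'$. It need not be unicellular or even connected.

By induction on the depth, every dart has the same type in $G'$ as in $G$. So $G$ is one of the re-pairings of $G'$ along $S$, and the two transitions have the same probability.

Moreover, whp only $o(n)$ darts of $G'$ are within distance $R$ of a cycle of length at most $2R+2$. This holds for the cycles already present in $G$. The types with fewer than $\sqrt n$ tails account for $O(\sqrt n)$ darts. When we explore a bounded ball, a re-paired edge of any other type leads back near the explored part with probability $O(n^{-1/2})$.

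\begin{lemma}\label{lem:repair}
Let $\beta'$ be an involution with $2(v-1)$ legs such that $\sigma\beta'$ has $\ell$ cycles, none made only of legs. There is a set of $j\le2\ell$ edges whose darts can be re-paired in at least $(j-1)!\,2^{-j}$ ways so as to leave a single cycle.
\end{lemma}

\begin{proof}
Let $W$ be a set of $j$ edges meeting every cycle. Cut them, and let $d_1,\dots,d_{\ell'}$ be the numbers of cut darts on the resulting cycles. The excess $\ell'-j-1$ is even. By the Walsh--Lehman formula for unicellular maps with given degrees \cite{WL,GS}, the number of re-pairings with a single cycle is
\[
\frac{(j-1)!}{4^{\gamma}}\sum_{\gamma_1+\dots+\gamma_{\ell'}=\gamma}\ \prod_i\binom{d_i}{2\gamma_i+1},\qquad 2\gamma=j+1-\ell' .
\]
Since $\sum_i\lfloor(d_i-1)/2\rfloor\ge2\gamma-1$, the sum is at least $1$ whenever $\gamma\ge0$. So we only need the excess to be non-positive.

Start with at most $\ell$ edges meeting every cycle; the excess is then less than $\ell$. Cutting an edge whose sides lie on different cycles lowers the excess by $2$, and any other cut leaves it unchanged. Once all edges are cut it equals $-2g$. Hence, while it is positive, the uncut graph is not a forest. Cut an edge which is not a bridge. If this does not lower the excess, its component now has two distinct faces, and we cut an edge separating two faces. This uses at most $\ell$ further edges in all.
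\end{proof}

\begin{lemma}\label{lem:switch}
For every $c>0$ the following holds for all large enough $R$. Let $\cE_n$ be a set of triples $(G,S,G')$, possibly depending on $\xi$. Suppose that for each $(S,G')$, at most a fraction $e^{-cn}$ of the re-pairings $G$ of $G'$ along $S$ give a triple in $\cE_n$. Then $\P\big((G_n,S,G')\in\cE_n\big)\to0$.
\end{lemma}

\begin{proof}
We will find a set $\cG$ of marked graphs, depending on $\xi$, such that $G'\in\cG$ whp and $|\cG|\le e^{cn/2}|\cA_n|$. This suffices. Given $\xi$, the map $\alpha\mapsto G$ is injective, the probability of $S$ depends only on its size, and re-pairing is symmetric. Hence
\[
\P(\cE_n,\ G'\in\cG\mid\xi)\le e^{-cn}|\cG|/|\cA_n|\le e^{-cn/2}.
\]

Let $\delta>0$. Choose a rule $\Phi$, reading a bounded ball of the triangulation and finitely many digits of the labels, which predicts the mark of the root of $\omega$ with error probability less than $\delta$. Call a dart of a marked graph \emph{verified} if its ball of radius $r'$ is a tree, matching parentheses inside this ball reveals the input of $\Phi$, and $\Phi$ returns the correct mark. For $r'$ large, a proportion at least $1-2\delta$ of the darts of $G$ are verified whp.

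Let $\cG$ consist of the marked graphs with $v-1$ legs of each kind, no isolated node, a proportion at least $1-3\delta$ of verified darts, and at most $\delta'n$ cycles of $\sigma\beta'$. Here $\delta'$ is small in terms of $c$, $\delta$ and $r'$. If the $R$-ball of a dart of $G'$ is a tree, its cycle under $\sigma\beta'$ is longer than $R$. Otherwise this cycle would be visible in its type, and would be a cycle of $\sigma\beta$. So $G'$ has at most $6n/R+o(n)$ cycles, and $G'\in\cG$ whp when $R$ is large.

Apply Lemma~\ref{lem:repair} to an element of $\cG$. For some $j\le2\delta'n$ we get at least $(j-1)!\,2^{-j}$ unicellular marked graphs, each with a proportion at least $1-4\delta$ of verified darts. For a given $j$, each of these arises from at most $\binom{3n}j(2j-1)!!$ elements of $\cG$. It is determined by its closure, which lies in $\cA_n$, together with the marks that $\Phi$ gets wrong on this closure. If $N$ is the number of possible marks, we obtain
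\[
|\cG|\le|\cA_n|\sum_{i\le24\delta n}\binom{6n}iN^i\sum_{j\le2\delta'n}\binom{3n}j\,j\,4^j .
\]
This is at most $e^{cn/2}|\cA_n|$ when $\delta$ and $\delta'$ are small.
\end{proof}

\subsection{Independence of the branches}

A dart $e$ which is not a leg is an oriented edge. It splits the covering tree into the part \emph{behind} $e$ and the part \emph{beyond} $e$. Sums over $e$ below run over such darts.

\begin{lemma}\label{lem:dec}
Let $s>1$. There is $C=C(a,s)$, and for every $L$ there is $\eps>0$, such that the following holds. Let $U_e,V_e$ be linear maps to $\R^d$ with $\ell^2$ operator norm at most $\eta$, determined by a bounded marked ball around $e$. Assume that $U_e$ reads only sites beyond $e$, and $V_e$ only sites behind $e$, within distance $L$. Let $F$ be uniformly integrable and satisfy \eqref{eq:hid}. Assume that for large $n$
\[
\E\|F\|^2\le2,\qquad\E\|(a-s)F\|^2\le\eps,\qquad\E\frac1n\sum_e\big(|U_eF|^2+|V_eF|^2\big)\le B^2 .
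\]
Then
\[
\limsup_{n\to\infty}\Big|\E\frac1n\sum_eU_eF\cdot V_eF\Big|\le C\eta(B+\eta).
\]
\end{lemma}

\begin{proof}
Perform the surgery with density $\eps$, the radius $R$ being chosen last. Let $a'$ be the operator of $G'$, and let $E'$ be its spectral subspace above $s'=(1+s)/2$. Types are preserved and most balls are trees. So if $R$ is large in terms of $j$, all but $o(n)$ diagonal entries of $(a')^{2j}$ are at most $1$. Hence for any $\zeta>0$ we have $\dim E'\le\zeta n$ whp, provided $R$ is large.

The function $(a'-a)F$ involves only the values of $F$ within distance $2r$ of $S\cup\beta S$. Since $S$ is sampled after $F$, we get $\E\|(a'-s)F\|^2\le C\eps$. Fix $M_0$ such that $\E[\|F\|^2;\|F\|>M_0]\le\eps$ for large $n$. Take a $\sqrt\eps$-net, depending only on $G'$, of the ball of radius $M_0$ in $E'$. It has at most $(1+2M_0/\sqrt\eps)^{\dim E'}$ elements, and it contains a function $F'$ with
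\begin{equation}\label{eq:close}
\E\|F-F'\|^2\le C\eps .
\end{equation}

Call a dart of $S\cup\beta S$ \emph{clear} if, once the selected edges are cut, its ball of radius $2L$ is a tree containing no other such dart. This depends only on $(S,G')$, and the $L$-balls of clear darts are disjoint. For $e\in S$, let $\hat V_e$ be the projection of $V_eF'$ on the ball of radius $M$ in $\R^d$ if $e$ is clear, and $0$ otherwise. Define $\hat U_e$ likewise from $U_eF'$ and the head $\beta e$. Put $\|W\|_S^2=(\eps n)^{-1}\sum_{e\in S}|W_e|^2$. We claim that
\begin{equation}\label{eq:hat}
\limsup\E\big[\|\hat U-UF\|_S^2+\|\hat V-VF\|_S^2\big]\le C\eta^2 .
\end{equation}
There are three errors. Replacing $F$ by $F'$ at the clear darts costs at most $\eta^2\|F-F'\|^2/\eps$, by disjointness, and we apply \eqref{eq:close}. Projecting $UF$ and $VF$ costs at most $\eta^2$ for $M$ large, by uniform integrability. Finally, given $G$ and $e\in S$, the darts $e$ and $\beta e$ are clear with probability at least $1-C_L\eps$, unless they are near a short cycle. So the darts that are not clear cost at most $C'_L\eps\eta^2+o(1)$. We choose $\eps\le1/C'_L$.

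For two families indexed by $S$, define
\[
Q(W,W')=\frac1{\eps n}\sum_{e\in S}(W_e-\overline W_e)\cdot W'_e,
\]
where $\overline W_e$ is the average of $W$ over the tails with the same type as $e$. Fix $(S,G')$ and an element $F'$ of the net. When $R$ is large, $U_e$ and $V_e$ are determined by the type of $e$. The values of $\hat U$ are then attached to the heads, and those of $\hat V$ to the tails, whatever the pairing. Under a uniform re-pairing, $Q(\hat U,\hat V)$ therefore has mean zero. A transposition changes it by at most $CM^2/(\eps n)$.

By Azuma's inequality, $|Q(\hat U,\hat V)|>\eta^2$ for at most a fraction $2e^{-3cn}$ of the re-pairings, where $c=c(\eta,\eps,M)$ \emph{does not depend on $R$}. Choose $\zeta$ so that the net has at most $e^{cn}$ elements when $\dim E'\le\zeta n$, and then choose $R$. By Lemma~\ref{lem:switch}, whp the true pairing satisfies $|Q(\hat U,\hat V)|\le\eta^2$ for all elements of the net at once. As $Q(\hat U,\hat V)$ is bounded, \eqref{eq:hat} and the Cauchy--Schwarz inequality give
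\[
\limsup|\E\,Q(UF,VF)|\le C\eta(B+\eta).
\]

It remains to remove the centring. We have $\E\|\overline{UF}\|_S^2\to0$. Indeed, types of vanishing frequency are negligible by uniform integrability, and for the others we use the law of large numbers for $S$ and \eqref{eq:hid}. Each $e$ lies in $S$ with probability $\eps/2$, so $\E\,Q(UF,VF)=\E\frac1{2n}\sum_eU_eF\cdot V_eF+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hidden}]
Suppose that \eqref{eq:goal} fails. Along a subsequence, the mean spectral measure of $a$ at $F$ converges to a measure whose support contains some $s>1$. Applying a polynomial in $a$ preserves uniform integrability and \eqref{eq:hid}. So, with $b=a/s$, for every $\delta>0$ we can find such an $F$ with
\[
\E\|F\|^2\to1,\qquad\limsup\E\|(b-1)F\|^2\le\delta .
\]
We will choose an integer $k$, then $K$, then $\delta$. On the limiting tree $\|b\|\le1/s$. We may thus use this bound for computations within any bounded distance of all but $o(n)$ sites, and we disregard the other sites.

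For a site $x$, consider the edges $e$ that start at distance $k$ from $x$ and point away from it. Let $\one_e$ be the indicator of the part beyond $e$, and put $Z_{x,e}=(b^K\one_eF)(x)$. These parts cover the complement of the $k$-ball of $x$. So $\sum_eZ_{x,e}$ differs from $(b^KF)(x)$ by a term of mean square at most $C_ks^{-2K}$, and
\begin{equation}\label{eq:one}
1\le3\,\E\frac1n\sum_x\Big(\sum_eZ_{x,e}\Big)^2+C_ks^{-2K}+C_K\delta+o(1).
\end{equation}

We expand the square. Since $(\one_eF)(x)=0$,
\[
Z_{x,e}=\sum_{j<K}\big(b^j[b,\one_e]F\big)(x)+\sum_{j<K}\big(b^j\one_e(b-1)F\big)(x).
\]
The commutator $[b,\one_e]$ involves only sites within distance $r$ of $e$, so only $j\ge k/r-1$ contribute to the first sum. Summing first over $x$ and then over $e$, we bound the diagonal terms by
\begin{equation}\label{eq:diag}
\E\frac1n\sum_{x,e}Z_{x,e}^2\le Cs^{-2k/r}+C_K\delta+o(1),
\end{equation}
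where $C$ does not depend on $k$ or $K$.

The other terms add up to $\sum_eU_eF\cdot V_eF$, where
\[
U_eF=(Z_{x,e})_x,\qquad V_eF=\Big(\sum_{e'\ne e}Z_{x,e'}\Big)_x ,
\]
and $x$ ranges over the sites at distance $k$ behind $e$. These maps read sites beyond and behind $e$ respectively, within distance $L=Kr+k$. They have norm at most $\eta=C_ks^{-K}$. For $\delta$ small, \eqref{eq:diag} allows us to take $B=C_k$ in Lemma~\ref{lem:dec}. So these terms contribute at most $C_ks^{-K}$, and \eqref{eq:one} becomes
\[
1\le Cs^{-2k/r}+C_ks^{-K}+C_K\delta .
\]
This is false for a suitable choice of $k$, $K$ and $\delta$.
\end{proof}

For a set $H$ of triangles, let $p(H)$ be the number of edges of $\Theta$ between $H$ and its complement. For $\theta<1/2$ the following consequence is contained in \cite{BCL}.

\begin{cor}\label{cor:cut}
Let $\delta>0$. The probability that some $H$ satisfies $\delta n\le|H|\le(2-\delta)n$ and $p(H)\le\gamma n$ tends to $0$ as $n\to\infty$ and then $\gamma\to0$.
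\end{cor}

\begin{proof}
Otherwise, along a subsequence, such a set with $p(H)=o(n)$ exists with probability bounded below. Let $f_n$ be its centred indicator, or $0$ if there is no such set. By Lemma~\ref{lem:unif}, $\E\|f_n\|^2$ is bounded below and $\E\|f_n-Af_n\|^2\to0$. By \eqref{eq:J}, $\langle f_n,J_n\phi\rangle\to0$ when $\phi$ is constant or lies in the range of $1-\bA$. These functions span a dense subspace of $\cH$. So $f_n$ is hidden, contradicting Theorem~\ref{thm:hidden}.
\end{proof}

\section{Small sets}\label{sec:small}

We now show that small subsets of $X_n$ almost satisfy the isoperimetric inequality of $\HH^2$. The difficulty is that a set of small hyperbolic area may contain very many triangles. We will see that these triangles then have a short boundary, which makes them unlikely.

\subsection{Counting pieces}

The \emph{body} of a set $H$ of triangles is defined as follows. If $\theta<1/2$, it is the union of the closed triangles in $X_n$. If $\theta=1/2$, it is the surface obtained by gluing them along their common sides only.

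We call $H$ a \textbf{piece} if its body is connected and its complement is non-empty and connected in $\Theta$. We then write $k=|H|$ and $p=p(H)$, and we let $\nu$ be minus the Euler characteristic of the body. The fundamental group of the body is free of rank $\nu+1$. If $\theta=1/2$, let $w$ be the number of interior vertices of the body. Then $k=2w+p+2\nu$, and the subgraph of $\Theta$ induced by $H$ has cycle rank $w+\nu+1$. If $\theta<1/2$ we set $w=0$.

Given $\eta>0$, call a piece \emph{$K$-dense} if
\[
p\le\eta k+K(w+\nu+1).
\]
The next lemma fixes $\eta$. Its proof is a first moment computation of the kind used in \cite{BL,BCL}.

\begin{lemma}\label{lem:count}
There is $\eta\in(0,1/2]$ such that for every $K$ the following holds for some $\delta>0$. Whp there is no $K$-dense piece with $\nu\ge1$ and $k\le\delta n$. The largest size of a $K$-dense piece with $\nu=0$ and $k\le\delta n$ is tight.
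\end{lemma}

\begin{proof}
Let $k\le\delta_0n$, with $\delta_0$ small. Suppose that the body, thickened to a surface, has genus $g'$ and $b$ boundary cycles, so that $\nu=2g'+b-2$. Put $j=g'+b-1\le\nu+1$. Coning off the boundary cycles gives a triangulation of genus $g'$ with $k+p\le4k$ faces and $b$ marked vertices. By \eqref{eq:crude}, for any $\kappa_2<\kappa_c$ the number of possible bodies is at most
\begin{equation}\label{eq:inner}
C^{1+p+\nu}\kappa_2^{-k/2}k^{\nu+2}.
\end{equation}
Replacing the body by one polygon per boundary cycle gives a connected map of genus $g-j$. We turn it into a triangulation with $2n'$ faces, from which it can be recovered in at most $(Cn)^b$ ways. The expected number of pieces with a given body is then at most
\begin{equation}\label{eq:outer}
(Cn)^b\,\frac{\tau(n',g-j)}{\tau(n,g)}\le(Cn)^b\Big(\frac C{n^2}\Big)^j\,\frac{\tau(n',g-j)}{\tau(n-2j,g-j)},
\end{equation}
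by the third item of Theorem~\ref{thm:BL}. Note that $b-2j=-\nu$.

If $\theta<1/2$ we cone off the polygons, so $n'=n-(k-p)/2$. Choose $\kappa_\theta<\kappa_1<\kappa_2<\kappa_c$. For $\delta_0$ small, all the ratios $\tau(m-1,g-j)/\tau(m,g-j)$ involved lie in $[\kappa_\theta/2,\kappa_1]$. So the last fraction in \eqref{eq:outer} is at most $C^{p+j}\kappa_1^{k/2}$.

If $\theta=1/2$ we add no vertex. We triangulate the polygons with three or more sides by diagonals, and collapse those with two sides. We remove the monogons one at a time; in the dual map this deletes a leaf and suppresses the node of degree $2$ that remains. Now $n'=n-2j-w$. Inserting a vertex of degree $3$ in a face shows that each ratio involved is at most $v/n=o(1)$. So the last fraction in \eqref{eq:outer} is at most $(v/n)^w$.

We multiply \eqref{eq:inner} by \eqref{eq:outer}, using $k=2w+p+2\nu$ in the second case. In both cases, the expected number of pieces with given $k,p,w$ and $\nu\ge0$ is at most
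\[
C^{1+p+\nu}e^{-ck}\,(k/n)^\nu\,q_n^{\,w},\qquad\text{with }q_n\to0 .
\]
Choose $\eta$ with $C^\eta\le e^{c/2}$. For large $n$, summing over the $K$-dense values of $p$ and $w$ gives at most $C_K\,k^2e^{-ck/2}(C_Kk/n)^\nu$. For $\nu=0$ this is summable in $k$. Its sum over $\nu\ge1$ and $k\le n/(2C_K)$ is $O(1/n)$.
\end{proof}

\subsection{Isoperimetry}

By a \emph{domain} we mean a compact connected subsurface of $X_n$ with smooth boundary.

\begin{lemma}\label{lem:capture}
For every $L\ge1$ there is $K$ such that, for every $\delta_1>0$, the following has probability tending to $1$ as $n\to\infty$ and then $\delta\to0$. Let $\Sigma$ be a domain meeting $\Theta$, whose $(L+8)$-neighbourhood $\Sigma^+$ has area at most $\delta n$. If $\theta=1/2$, assume also that every point of $\Sigma$ is within distance $L$ of $\Theta$. Then there is a piece with $k\le\delta_1n$ such that:
\begin{enumerate}
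\item it contains both ends of every edge of $\Theta$ that meets $\Sigma$;
\item up to conjugacy, the image of the fundamental group of its body in $\pi_1(X_n)$ contains the image of $\pi_1(\Sigma)$;
\item $p\le\eta k+K\big(\mu(\Sigma^+)+w+\nu+1\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a node \emph{near} if it is within distance $L+4$ of $\Sigma$. We first find a set $H_0$ with connected body that satisfies the first two items, and such that the set $N$ of its near nodes has $|H_0|\le C_L|N|$.

If $\theta<1/2$, take the ends of the edges meeting $\Sigma$. They are all near. A path in $\Sigma$ crossing a face of $\Theta$ can be pushed onto two edges of $T_n$ joined at the centre of that face. This gives connectedness and the second item.

If $\theta=1/2$ we have to go around the faces. Let $x\in\Sigma$ lie inside a face, which we identify with the unit disc. The lift of $\Theta$ to $\HH^2$ is connected and unbounded, and comes within distance $L$ of a lift of $x$. By Beurling's projection theorem, the sides within distance $L+2$ of $x$ have harmonic measure at least $c_L>0$ from $x$. Their ends are near.

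The Poisson kernel at $x$ is a mixture of uniform densities on arcs centred at $x/|x|$. Hence $x/|x|$ lies in an interval $I_x$ of consecutive sides, a proportion at least $c_L/3$ of which have near ends. If $x=0$ we take the whole boundary as $I_x$. Let $H_0$ consist of the ends of the edges meeting $\Sigma$ and of the sides in all the $I_x$. In each face the union of the $I_x$ has a subcover of multiplicity at most $2$, so $|H_0|\le C_L|N|$. Radial projection, in the faces whose centre is not in $\Sigma$, moves $\Sigma$ into the body of $H_0$. Its image is connected and meets every $I_x$, so this body is connected.

Next we shorten the boundary. Let $\psi:X_n\to[0,1]$ be $1$-Lipschitz, equal to $1$ within distance $L+5$ of $\Sigma$ and to $0$ beyond distance $L+6$. For a node $t$, let $\bar\psi(t)$ be the average of $\psi$ over the unit ball around $t$ in the universal cover of $Y_n$. Then $\bar\psi=1$ on $N$. The Poincar\'e inequality on $Y_n$ and the conformal invariance of the Dirichlet energy give
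\[
\sum_{t\sim t'}\big(\bar\psi(t)-\bar\psi(t')\big)^2\le C\mu(\Sigma^+).
\]
For $u\in(0,1)$, let $S_u$ be the union of the components of $\{\bar\psi>u\}$ in $\Theta$ that meet $N$. Let $y(t)=\sup\{u:t\in S_u\}\le\bar\psi(t)$, with $\sup\emptyset=0$. Then
\[
\int_0^12u\,p(S_u)\,du\le2\sum_t\sum_{t'\sim t}y(t)\,|\bar\psi(t)-\bar\psi(t')|\le\eta\sum_ty(t)^2+\frac C\eta\,\mu(\Sigma^+).
\]
Since $\sum_ty(t)^2=\int_0^12u|S_u|\,du$, some $u$ satisfies
\begin{equation}\label{eq:level}
p(S_u)\le\eta|S_u|+C\mu(\Sigma^+).
\end{equation}
Let $H_1=H_0\cup S_u$. Its body is connected and $|H_1|\le C_L|S_u|$.

The unit $Y_n$-ball around each node of $S_u$ lies in $\Sigma^+$. By Lemma~\ref{lem:unif}, the area of the part of this ball inside the triangle is bounded below for all but a small proportion of the triangles. So $|H_1|/n$ is small when $\delta$ is. By Corollary~\ref{cor:cut}, the complement of $H_1$ has a component with at least $(2-\delta_1)n$ nodes. Let $H$ be the complement of that component. It is a piece containing $H_1$, and $p(H)\le p(H_1)$.

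If $\theta<1/2$, then $H_1=S_u$ and \eqref{eq:level} gives the third item. If $\theta=1/2$, comparing the cycle ranks of $S_u$ and $H$ gives $|S_u|-p(S_u)\le2(w+\nu+1)$. Together with \eqref{eq:level} and $\eta\le1/2$, this bounds $|S_u|$ by $C(\mu(\Sigma^+)+w+\nu+1)$. We conclude using $p(H)\le3C_L|S_u|$.
\end{proof}

\begin{prop}\label{prop:FK}
The inverse of the systole of $X_n$ is tight. For every $\eps>0$, with probability tending to $1$ as $n\to\infty$ and then $\delta\to0$, every Lipschitz function $\phi$ whose support has area at most $\delta n$ satisfies
\[
\|\nabla\phi\|^2\ge\big(\tfrac14-\eps\big)\|\phi\|^2 .
\]
\end{prop}

\begin{proof}
Suppose that the systole $\ell$ is small. In the collar of a shortest geodesic, let $\Sigma$ be the union of the equidistant circles of length at most $1$. Each of them meets $\Theta$, and $\mu(\Sigma^+)$ is bounded. Lemma~\ref{lem:capture} with $L=1$ gives a $K$-dense piece with $\nu\ge0$, for a fixed $K$. Edges of $\Theta$ have length at most $\log3$, so this piece has at least $c\log(1/\ell)$ nodes. Lemma~\ref{lem:count} then gives the first assertion. We may assume from now on that the systole is at least some fixed $\ell_0\in(0,1)$.

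If $\theta=1/2$ we first reduce to functions supported near $\Theta$. Let $\vartheta=\frac\pi2\min(1,d(\cdot,\Theta)/L)$. Then
\[
\|\nabla\phi\|^2\ge\|\nabla(\phi\cos\vartheta)\|^2+\|\nabla(\phi\sin\vartheta)\|^2-(\pi/2L)^2\|\phi\|^2 .
\]
The function $\phi\sin\vartheta$ vanishes on $\Theta$. Each face lifts to $\HH^2$, so its Rayleigh quotient is at least $1/4$. Taking $L$ large, it is enough to treat $\phi\cos\vartheta$, which is supported within distance $L$ of $\Theta$.

By Cheeger's inequality it now suffices to exclude domains $\Sigma$ of area at most $2\delta n$ such that
\begin{equation}\label{eq:bad}
\operatorname{length}(\partial\Sigma)\le(1-\eps)\mu(\Sigma),
\end{equation}
and which lie within distance $L+1$ of $\Theta$ if $\theta=1/2$. Such a domain does not lift to $\HH^2$, so it meets $\Theta$. A boundary component shorter than $\ell_0$ bounds a disc of diameter less than $1$ outside $\Sigma$. We add these discs to $\Sigma$. This preserves \eqref{eq:bad} and at most doubles the area. All boundary components now have length at least $\ell_0$, so
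\[
\mu(\Sigma^+)\le\mu(\Sigma)+C\operatorname{length}(\partial\Sigma)\le C\mu(\Sigma),\qquad C=C(L,\ell_0).
\]

Take the piece given by Lemma~\ref{lem:capture}, applied with $L+2$. Let $\Gamma$ be the image of its fundamental group in $\pi_1(X_n)$. It has $\nu+1<2g$ generators, so it has infinite index and is free of rank at most $\nu+1$. The domain $\Sigma$ lifts to $\Gamma\backslash\HH^2$. In particular $\Gamma$ is non-trivial, and the convex core has area at most $2\pi\nu$. If $d$ is the distance to the core, the vector field $\tanh(d)\nabla d$ has norm at most $1$, and divergence $1$ outside the core. Hence
\[
\mu(\Sigma)\le\operatorname{length}(\partial\Sigma)+2\pi\nu .
\]
With \eqref{eq:bad} this gives $\nu\ge1$ and $\mu(\Sigma^+)\le C\nu/\eps$. So the piece is $K$-dense, with $K$ depending only on $\eps$, $L$ and $\ell_0$. For $\delta_1$ small this is excluded by Lemma~\ref{lem:count}.
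\end{proof}

\begin{cor}\label{cor:UI}
Let $\eps>0$. If $\|f_n\|\le1$ and $f_n$ is a combination of eigenfunctions with eigenvalues at most $1/4-2\eps$, then $(f_n)$ is uniformly integrable.
\end{cor}

\begin{proof}
We follow the usual passage from a Faber--Krahn inequality to heat decay \cite{Gri}, on the event of Proposition~\ref{prop:FK}. Let $B$ be a set of area at most $n/M^2$. Let $\phi\ge0$ be supported in $B$ with $\|\phi\|=1$, and let $u=e^{-t\Delta}\phi$. Then $\int u\,d\mu\le n/M$. The proposition applies to $(u-1/(\delta M))_+$ and gives
\[
\|\nabla u\|^2\ge\big(\tfrac14-\eps\big)\big(\|u\|^2-2/(\delta M^2)\big).
\]
Therefore $\|u\|^2\le e^{-2(1/4-\eps)t}+2/(\delta M^2)$. By duality,
\[
\|\one_Bf_n\|^2\le e^{-2\eps t}+2e^{t/2}/(\delta M^2).
\]
Take $B=\{|f_n|>M\}$, and choose $\delta$ small, then $t$ large, then $M$ large.
\end{proof}

\section{Identifying the limit}\label{sec:limit}

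Fix an orthonormal basis $(e_i)$ of $\cH$ made of bounded functions of bounded balls.

\begin{prop}\label{prop:split}
Let $s\ge h_0$, and let $W$ be the spectral subspace of $\bA$ for $(s,1]$. Let $(f_n)$ be uniformly integrable with $\|f_n\|\le1$. If $\langle f_n,J_n\phi\rangle\to0$ in probability for all $\phi\in W$, then
\[
\limsup\E\big[\langle f_n,Af_n\rangle-s\|f_n\|^2\big]\le0 .
\]
\end{prop}

\begin{proof}
Let $c_{n,i}=\langle f_n,J_ne_i\rangle$, and set
\[
\phi_n^j=\sum_{i\le j}c_{n,i}\,e_i,\qquad\ell_n^j=\sum_{i\le j}c_{n,i}\,J_ne_i .
\]
Pass to a subsequence along which each $\E c_{n,i}^2$ converges. By \eqref{eq:J} the limits have sum at most $1$. If $j_n\to\infty$ slowly enough, then $f_n^\perp=f_n-\ell_n^{j_n}$ is hidden, and
\[
\limsup_n\E\|f_n-\ell_n^j-f_n^\perp\|^2\xrightarrow[j\to\infty]{}0 .
\]
In particular $f_n^\perp$ is uniformly integrable.

We may thus replace $f_n$ by $\ell_n^j+f_n^\perp$, with errors that vanish in mean as $n$ and then $j$ tend to infinity. In the quadratic form of $A-s$, the cross terms vanish by \eqref{eq:J}, because $f_n^\perp$ is hidden. The term in $f_n^\perp$ is asymptotically non-positive by Theorem~\ref{thm:hidden}. The remaining term is $\langle\phi_n^j,(\bA-s)\phi_n^j\rangle\le\|P\phi_n^j\|^2$, where $P$ is the projection on $W$. Up to the same errors, $\|P\phi_n^j\|^2$ equals
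\[
\sum_{i\le j}c_{n,i}\langle f_n-f_n^\perp,J_nPe_i\rangle,
\]
which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:unif}, whp $X_n$ contains any given number of disjoint embedded balls of any given radius. Hence $\lambda_k(X_n)\le1/4+o(1)$ in probability.

Let $s_k$ be the supremum, over subspaces of $\cH$ of dimension $k+1$, of the minimum of the Rayleigh quotient of $\bA$. Let $1=s_0^n\ge s_1^n\ge\cdots$ be the largest eigenvalues of $A$ on $X_n$. By \eqref{eq:J} we have $s_k^n\ge s_k-o(1)$ in probability.

Suppose that $s_k\ge h_0+2\eps$ for all $k$. Let $j_n\to\infty$ slowly. Whp the spectral subspace of $A$ above $h_0+\eps$ has dimension more than $j_n$, so it contains a unit vector orthogonal to $J_ne_1,\dots,J_ne_{j_n}$. This sequence is hidden, and it is uniformly integrable by Corollary~\ref{cor:UI}. That contradicts Theorem~\ref{thm:hidden}. Therefore $\lim_ks_k\le h_0$, and the spectrum of $\bA$ above $h_0$ is discrete. As the eigenvalue $1$ is simple, $s_1<1$. Define $\Lambda_k(\theta)\in(0,1/4]$ by
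\[
h(\Lambda_k(\theta))=\max(s_k,h_0).
\]
Then $\Lambda_k(\theta)\to1/4$ as $k\to\infty$.

Now let $s=\max(s_k,h_0)$. The space $W$ of Proposition~\ref{prop:split} has dimension at most $k$. On the event $\{s_k^n\ge s+\eps\}$, choose a unit vector $f_n$ in the span of the first $k+1$ eigenfunctions, orthogonal to the images under $J_n$ of a basis of $W$. Off this event put $f_n=0$. By Corollary~\ref{cor:UI} and Proposition~\ref{prop:split}, the probability of the event tends to $0$. We have $s_k^n=h(\lambda_k(X_n))$ as soon as either side exceeds $h_0$. Together with the two bounds above, this proves that $\lambda_k(X_n)\to\Lambda_k(\theta)$.

If $\theta=1/2$, then $\cH$ is the $L^2$ space of the modular surface, whose spectrum is contained in $\{0\}\cup[1/4,\infty)$; see \cite[Chapter 11]{Iwa}. So $\Lambda_1(1/2)=1/4$. Finally, the convergence holds for every sequence $g_n$ with $g_n/n\to\theta$, and a diagonal argument shows that $\Lambda_k$ is continuous.
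\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
The normalized area of $X_n$ has bounded density with respect to that of $Y_n$, so the first assertion follows from Lemma~\ref{lem:unif}. The second is part of Proposition~\ref{prop:FK}. A ball of radius $(1-\gamma)\log g$ has area $o(g)$, which gives the lower bound on the distance.

Let $R=(1+\gamma)\log g$. Averaging over circles of radius $R$ multiplies an eigenfunction of eigenvalue $\lambda$ by the spherical function $\varphi_\lambda(R)$, and
\[
|\varphi_\lambda(R)|\le C(1+R)\exp\Big(-\Big(\tfrac12-\sqrt{(\tfrac14-\lambda)_+}\Big)R\Big).
\]
Let $P(x,y)$ be the kernel of this operator composed with $A$. It vanishes when $d(x,y)>R+1$. So, given $X_n$, the probability that $d(x_n,y_n)>R+1$ is at most
\[
\iint\Big(P(x,y)-\frac1{\mu(X_n)}\Big)^2d\mu(x)\,d\mu(y)=\sum_{k\ge1}\varphi_{\lambda_k}(R)^2h(\lambda_k)^2 .
\]
By Theorem~\ref{thm:main}, boundedly many terms have $\lambda_k\le1/4-\eps$, and each of them tends to $0$. The others add up to at most $CR^2e^{-(1-2\sqrt\eps)R}\operatorname{tr}A^2$. The bound on the systole makes $\operatorname{tr}A^2/g$ tight. So this sum tends to $0$ in probability when $\eps$ is small in terms of $\gamma$.
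\end{proof}

\section{Questions and remarks}

\paragraph{The role of enumeration.}
Proofs of optimal gaps by trace methods use expansions of expectations in powers of $1/n$. We used no such expansion. Once the local limit is known, Theorem~\ref{thm:hidden} only needs the fact that every unicellular map with balanced parentheses closes into a triangulation of the right genus. The exact constants of Theorem~\ref{thm:BL} enter only in Lemma~\ref{lem:count}, through the strict inequality $\kappa_\theta<\kappa_c$.

\paragraph{Open questions.}
We end with three problems left open by this work.

\begin{open}
Is $\Lambda_1(\theta)=1/4$ for every $\theta$? By Section~\ref{sec:limit}, this holds if and only if the uniformized PSHT carries no non-constant equivariant eigenfunction of finite variance with eigenvalue below $1/4$.
\end{open}

\begin{open}
What happens when $g_n\to\infty$ and $g_n=o(n)$? We expect $\lambda_1(X_n)\to1/4$, but we do not even know that $\Lambda_1(\theta)$ stays away from $0$ as $\theta\to0$.
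\end{open}

\begin{open}
Do Theorems~\ref{thm:main} and~\ref{thm:dist} hold for other face degrees, and in particular for the Belyi surfaces of the unicellular maps of \cite{ACCR}?
\end{open}

\end{document}
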